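# Admissible representations of infinite-dimensional classical groups over local fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible admissible unitary representations of infinite-rank classical groups over local fields, and prove that every admissible factor representation is of type I. Over ℝ and ℂ all of them occur in oscillator representations. This settles Olshanski's completeness problem for the ten infinite-rank pairs of noncompact type. Over a non-archimedean field there is exactly one further series, induced from stabilizers of lattices. The result covers GL(∞) over every local field, and the orthogonal, symplectic and unitary groups in odd residue characteristic.

## 1. Introduction

Let $G=\bigcup G_n$ be an infinite-dimensional classical group, and let $K=\bigcup K_n$ be the union of the standard maximal compact subgroups. Let $K_{>n}\subset K$ be the subgroup fixing the first $n$ coordinates. Following Olshanski, a unitary representation $(\pi,H)$ of $G$ is *admissible* if the spaces $H_n$ of $K_{>n}$-fixed vectors have dense union. The basic problem is to list the irreducible admissible representations.

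**Known results over ℝ and ℂ.** Olshanski solved the problem for groups of finite rank [O1]. In infinite rank he constructed large families by Howe duality and conjectured that they are complete [O2]. There are ten infinite-rank groups of noncompact type:
$$GL(\infty,\mathbb C),\quad Sp(2\infty,\mathbb C),\quad O(2\infty,\mathbb C),$$
$$GL(\infty,\mathbb R),\ \ GL(\infty,\mathbb H),\ \ Sp(2\infty,\mathbb R),\ \ O(\infty,\infty),\ \ U(\infty,\infty),\ \ Sp(\infty,\infty),\ \ SO^*(2\infty).$$
Their representations with a $K$-fixed vector are known; see [O2], [P] and [N1, §1.4]. Nessonov [Ns] proved completeness for the three complex groups. I know of no proof for the other seven.

**Known results over $p$-adic fields.** The Weil representation of $Sp(2\infty,\mathbb Q_p)$ was studied in [NNO]. For $G=GL(\infty,\mathbb Q_p)$, Neretin [N2] proved that admissibility is equivalent to continuity on the completed group of integer matrices, and that admissible representations extend to a category of double cosets. In [N3], building on Tsankov [T], he classified the representations of $K=GL(\infty,\mathbb Z_p)$ for $p\ne2$. Bufetov and Qiu [BQ] classified ergodic measures on spaces of infinite $p$-adic matrices. For $G$ itself I know of no previous classification, even of spherical representations.

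### 1.1 The groups

Let $F$ be a local field. Let $D$ be a finite-dimensional algebra with involution $a\mapsto\bar a$, such that $F$ is the set of fixed central elements. We assume that $D$ is a division algebra, or is $D_0\times D_0^{\rm op}$ with $D_0$ a division algebra and the exchange involution (the *split case*). On $\mathbb H$ we take the standard involution. For non-archimedean $F$, let $R$ be the maximal order of $D$.

We fix a central $\kappa\in D$ with $\kappa+\bar\kappa=1$. For non-archimedean $F$ we require $\kappa\in R$. Such a $\kappa$ exists in odd residue characteristic. It also exists, in any residue characteristic, if $D$ is split or an unramified quadratic extension.

Fix $\varepsilon=\pm1$. Let $X$ be the right $D$-module with basis $e_j,f_j$ $(j\ge1)$ and the form
$$[xa,yb]=\bar a[x,y]b,\quad [y,x]=\varepsilon\overline{[x,y]},\quad [e_i,f_j]=\delta_{ij},\quad [e_i,e_j]=[f_i,f_j]=0 .$$
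Let $G$ be the group of isometries fixing all but finitely many basis vectors. In the split case $G=GL(\infty,D_0)$.

For archimedean $F$, let $K$ be the stabilizer of the standard Euclidean norm. This gives the ten pairs above. For non-archimedean $F$, let $K$ be the stabilizer of the $R$-span $\Lambda$ of the basis.

We call the indices $j$ *sites*. For a set $I$ of sites, $X_I,\Lambda_I,G_I,K_I$ denote the objects supported on $I$. The subscripts $n$ and $>n$ stand for $\{1,\dots,n\}$ and its complement. Representations act on separable Hilbert spaces and are continuous on each $G_n$.

*Projective representations.* If $F$ is archimedean and $D$ is a division algebra, we also allow projective representations. That is, $G$ may be replaced by a central extension by the circle, Lie over each $G_n$, with a given continuous splitting over $K$. The circle acts by scalars, and we keep the notation $G$.

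Two facts make this harmless. First, unipotent subgroups have canonical lifts compatible with conjugation, obtained by exponentiating in the derived Lie algebra. Second, elements with disjoint supports still commute, since $G_I$ is generated by $K_I$ and unipotent elements when $|I|\ge2$.

### 1.2 Two families of representations

**The oscillator series.** Let $W$ be a free left $D$-module of finite rank $k\ge0$ with a nondegenerate form satisfying
$$(ax,by)=a(x,y)\bar b,\qquad (y,x)=-\varepsilon\overline{(x,y)}.$$
The group $G_n$ acts projectively on $L^2(W^n)=L^2(W)^{\otimes n}$ by the Weil representation, recalled in §2.

A *vacuum* is a unit vector $\Omega\in L^2(W)$ such that the line through $\Omega^{\otimes n}$ is $K_n$-stable for all $n$. By Lemma 3, a vacuum is a centred Gaussian or a multiple of the indicator function of a self-dual lattice. We normalize it by $\Omega(0)>0$. Its stabilizer $C$ in the isometry group $U(W)$ is compact.

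Let $\mathcal F=\bigotimes_{j\ge1}(L^2(W),\Omega)$ be the infinite tensor product. An *oscillator representation* is a representation $\omega$ of $G$ on $\mathcal F$ that lifts the projective Weil representation and in which $K$ fixes $\Omega^{\otimes\infty}$. For $\sigma\in\widehat C$ put
$$\Theta(\omega,\sigma)=\operatorname{Hom}_C(\sigma,\mathcal F).$$

Two such lifts differ by a character of $G$ trivial on $K$. A lift always exists for $GL$, and, with the above convention, for archimedean $F$. In the remaining cases its existence is a finite-dimensional splitting question; see [Ku]. For instance, for $p$-adic $Sp$ it exists exactly when $k$ is even.

**The lattice series** ($F$ non-archimedean). A *lattice* in $X$ is a module $A=A_n\oplus\Lambda_{>n}$, for some $n$ and some $R$-lattice $A_n$ in $X_n$. Put $A^\#=\{x:[A,x]\subset R\}$, and call $A$ *integral* if $A\subset A^\#$.

Let $G_A$ be the stabilizer of an integral lattice $A$. Let $U_A$ be the kernel of its action on the finite module $A^\#/A$. For an irreducible representation $\tau$ of the finite group $G_A/U_A$ put
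$$I(A,\tau)=\operatorname{Ind}_{G_A}^G\tau .$$

### 1.3 Results

**Theorem 1.**

1. The representations $\Theta(\omega,\sigma)$ and $I(A,\tau)$ are irreducible and admissible.
2. Every admissible factor representation of $G$ is a multiple of one of them. In particular, it is of type I. For archimedean $F$, the $\Theta(\omega,\sigma)$ exhaust the irreducible admissible representations.
3. The two series are disjoint. We have $\Theta(\omega,\sigma)\cong\Theta(\omega',\sigma')$ if and only if an isometry $W\to W'$ carries $(\Omega,\omega,\sigma)$ to $(\Omega',\omega',\sigma')$. We have $I(A,\tau)\cong I(A',\tau')$ if and only if the pairs are $G$-conjugate.

For the group in [N2] the answer is as follows.

**Corollary 2.** Let $F$ be any non-archimedean local field, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field of order $q$. The irreducible admissible representations of $(GL(\infty,F),GL(\infty,\mathcal O))$ are parametrized without repetition by:

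- triples $(k,\sigma,\chi)$, where $k\ge0$, $\sigma$ is an irreducible representation of $GL(k,\mathcal O)$, and $\chi$ is an unramified unitary character of $F^\times$;
- pairs $(\lambda,\tau)$, where $\lambda$ is a partition and $\tau$ is an irreducible representation of $\operatorname{Aut}\big(\bigoplus_i\mathcal O/\varpi^{\lambda_i}\big)$.

The spherical functions are the indicator function of $K$ and the functions
$$g\mapsto\chi(\det g)\,q^{-\frac k2\sum_i|\nu_i|},\qquad k=0,1,2,\dots,$$
where the $\varpi^{\nu_i}$ are the elementary divisors of $g$.

The theorem does not cover the real pairs of compact type, or the pairs $(G^m,\operatorname{diag}K)$ with $m>1$ that also appear in [N2].

**Method.** The rank of a representation, and its analysis by the Stone–von Neumann theorem, come from the finite-dimensional theory of Howe [H] and Li [L]. The use of weak limits of group elements is Olshanski's. Nessonov [Ns] used the asymptotic spherical function, restriction to groups like $J_r$ below, and the shift.

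We combine these with a quantum de Finetti argument in the spirit of [S] and [HM]. It produces the vacuum directly, so no classification of spherical functions is needed as input. It also shows that infinite rank is impossible over ℝ and ℂ. Over non-archimedean fields, infinite rank yields a system of imprimitivity on lattices.

## 2. Oscillator representations

### 2.1 Formulas

For $a\in GL_m(D)$, let $\ell(a)\in G_m$ send $e_j$ to $\sum_i e_ia_{ij}$ and preserve the span of the $f_j$. For $a\in D^\times$, let $d_j(a)$ send $e_j\mapsto e_ja$ and $f_j\mapsto f_j\bar a^{-1}$. The group $K$ contains the finite permutations of sites and the maps $e_j\mapsto f_j$, $f_j\mapsto\varepsilon e_j$.

Regard $v=(v_1,\dots,v_r)\in X^r$ as a map $D^r\to X$, and put $v^\dagger x=([v_i,x])_i$. Let $e=(e_1,\dots,e_r)$. For $b\in\operatorname{Mat}_r(D)$ and $v\in(X_{>r})^r$ define the isometries
$$z(b)=1+e(b-\varepsilon b^*)e^\dagger,\qquad u(v)=1+Y+\kappa Y^2,\quad Y=ve^\dagger-\varepsilon ev^\dagger .$$
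Here $Y$ is skew-adjoint, $YY'=-\varepsilon e\,v^\dagger v'\,e^\dagger$, and triple products vanish. Hence
$$u(v)u(v')=u(v+v')\,z(\varepsilon\kappa\,v'^\dagger v).\tag{1}$$

Let $Z_r$ be the group of all $z(b)$. Let $J_r$ be generated by $Z_r$, the $u(v)$ and $G_{>r}$. Then $Z_r$ is central in $J_r$, and $gu(v)g^{-1}=u(gv)$ for $g\in G_{>r}$. Also $Z_m\subset J_r$ for all $m\ge r$.

Let $\psi$ be a nontrivial character of $F$ composed with the reduced trace $D\to F$. Thus $\psi(ab)=\psi(ba)$ and $\psi(\bar a)=\psi(a)$. The characters of $Z_r$ are
$$z(b)\mapsto\psi(\operatorname{tr}b\beta),\qquad \beta\in\mathcal H_r=\{\beta\in\operatorname{Mat}_r(D):\beta^*=-\varepsilon\beta\}.$$

On $X\otimes_DW$ consider the $G\times U(W)$-invariant bicharacter
$$c(v\otimes x,\,v'\otimes x')=\psi\big(\varepsilon\kappa[v',v](x,x')\big).$$
A *Weyl system* is a family of unitaries, continuous on finite-dimensional subspaces, with $\rho(w)\rho(w')=c(w,w')\rho(w+w')$. By the Stone–von Neumann–Mackey theorem, every Weyl system on $X_n\otimes W$ is a multiple of the following irreducible one on $L^2(W^n)$:

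- $\rho(e_j\otimes y)$ multiplies by $\psi((y,x_j))$;
- $\rho(f_j\otimes y)$ replaces $x_j$ by $x_j-y$.

The projective Weil representation is defined by $\omega(g)\rho(w)\omega(g)^{-1}=\rho(gw)$. Up to a scalar, $\omega(\ell(a))$ is the substitution $x\mapsto a^*x$.

For $x\in W^r$ write $\beta(x)=((x_i,x_j))_{i,j}$ and $v\otimes x=\sum_i v_i\otimes x_i$. Write $\mathcal F=L^2(W^r;\mathcal F_{>r})$. In every oscillator representation,
$$\omega(z(b))\Phi(x)=\psi(\operatorname{tr}b\beta(x))\,\Phi(x),\qquad \omega(u(v))\Phi(x)=\rho(v\otimes x)\,\Phi(x).\tag{2}$$

Indeed, conjugating the Weyl operators gives the first formula up to a character of $Z_r$. That character is invariant under the contractions by $\ell(a)$, $a\in F^\times$, so it is trivial. If the $v_i$ lie in the span of the $e_j$, the second formula is a case of the first for a larger $r$. The general case follows by conjugating with $G_{>r}$ and using (1).

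### 2.2 Vacua

**Lemma 3.**

1. Let $\mu$ be an absolutely continuous probability measure on $W$. Suppose $\mu\otimes\mu$ is invariant under all $a\in GL_2(D)$ with $\ell(a)\in K$. Then $\mu$ is a centred Gaussian if $F$ is archimedean, and the Haar measure of an $R$-lattice otherwise.
2. For archimedean $F$, a vacuum is a multiple of $e^{-Q}$, where $Q$ is a complex-valued quadratic form on the real space $W$ and $\operatorname{Re}Q>0$. For non-archimedean $F$, the vacua are, up to phase, the normalized indicator functions of the $R$-lattices that are self-dual for $\psi((\cdot,\cdot))$.
3. For a vacuum $\Omega$ and $g\in G_n$, we have $\langle\omega(g)\Omega^{\otimes n},\Omega^{\otimes n}\rangle\ne0$.

*Proof for archimedean $F$.* Part 1 is Maxwell's characterization of Gaussian measures by rotation invariance, applied to each real linear functional.

For part 2, the line through $\Omega\otimes\Omega$ is $O(2)$-stable, so the vector is $SO(2)$-fixed. The Bargmann transform commutes with rotations. Let $B$ be the transform of $\Omega$, a nonzero entire function. Differentiating the invariance of $B(\zeta)B(\eta)$ gives
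$$\eta\cdot\frac{\nabla B}{B}(\zeta)=\zeta\cdot\frac{\nabla B}{B}(\eta).$$
Let $\eta$ run through a basis on which $B\neq0$. We see that $\nabla B/B$ is linear. Thus $B$, and hence $\Omega$, is a centred Gaussian.

Weil operators preserve the class of centred Gaussians [F, Ch. 4], and two such Gaussians are never orthogonal. This gives part 3.

*Proof for non-archimedean $F$.* Let $M$ be the compact group of translations preserving $\mu$. For $a\in R$, invariance under $(x,y)\mapsto(x+ay,y)$ says that $ay\in M$ for $\mu$-almost every $y$. Taking $a=1$ shows that $M$ is open and $\mu$ is its Haar measure. It then follows that $RM\subset M$. This proves part 1.

Apply this to the measure with density $|\Omega|^2$. The same shear with $a=1$ gives a constant $c_0$ with $\Omega(\cdot+y)=c_0\Omega$ for almost all $y\in M$. By continuity this holds for all $y\in M$. So $c_0=1$ and $\Omega$ is constant on $M$.

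Now $\rho(f_1\otimes y)$ fixes $\Omega$ exactly when $y\in M$. Likewise $\rho(e_1\otimes y)$ fixes $\Omega$ exactly when $y$ lies in the dual of $M$. An element of $K_1$ takes $e_1$ to $f_1$, so $M$ is self-dual.

Conversely, let $M$ be self-dual and put $L=\Lambda_n\otimes M$. The average of $\rho$ over $L$ is the projection onto $\Omega^{\otimes n}$. Since $K_n$ preserves $L$, the vector $\Omega$ is a vacuum.

Finally, $\langle\rho(w)\Omega^{\otimes n},\Omega^{\otimes n}\rangle=1_L(w)$. Averaging over $gL$ gives
$$|\langle\omega(g)\Omega^{\otimes n},\Omega^{\otimes n}\rangle|^2=|gL/(L\cap gL)|^{-1}>0.\qquad\square$$

### 2.3 Duality and uniqueness

Over ℝ and ℂ, the duality in the next proposition goes back to Olshanski [O2]. The proof below works for all fields.

**Proposition 4.** Let $\omega$ be an oscillator representation.

1. The algebra $\omega(G)''$ is the commutant of $C$, and every $\sigma\in\widehat C$ occurs in $\mathcal F$.
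2. The function $\varphi(g)=\langle\omega(g)\Omega^{\otimes\infty},\Omega^{\otimes\infty}\rangle$ determines $(W,\Omega,\omega)$ up to isometry.

*Proof.* Put $\mathcal M=\omega(G)''$. Use (2) with $r=k$, the rank of $W$. The set $\mathcal Y\subset W^k$ of bases of $W$ has full measure.

The algebra $\mathcal M$ contains multiplication by all bounded Borel functions of $\beta(x)$. For $v\in(X_1)^k$, move $v$ to site $j$ and let $j\to\infty$. The corresponding operators $\omega(u(v))$ converge weakly to multiplication by
$$\gamma_v(x)=\langle\rho(v\otimes x)\Omega,\Omega\rangle .$$
So these multiplications also belong to $\mathcal M$.

Suppose $x,x'\in\mathcal Y$ and $\beta(x)=\beta(x')$. Then $x'=hx$ with $h\in U(W)$. If also $\gamma_v(x)=\gamma_v(x')$ for a dense set of $v$, then $\Omega$ and $h^{-1}\Omega$ define the same state on all Weyl operators. Hence $h\in C$. Thus $\beta$ and countably many $\gamma_v$ separate the $C$-orbits, and $\mathcal M\supset L^\infty(\mathcal Y/C)$.

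Choose a Borel section $\mathcal Y_0$ of the free action of $C$ on $\mathcal Y$. The map $\Phi\mapsto\big((h,x)\mapsto h^{-1}\Phi(hx)\big)$ identifies
$$\mathcal F\cong L^2(C)\otimes L^2(\mathcal Y_0;\mathcal F_{>k}).$$
The group $C$ acts by the regular representation on the first factor. So every $\sigma$ occurs.

In this picture $\omega(u(v))$ acts only on the second factor, by the field $x\mapsto\rho(v\otimes x)$. For each $x$ these operators act irreducibly on $\mathcal F_{>k}$. Together with $L^\infty(\mathcal Y_0)$, they therefore generate all decomposable operators on the second factor.

An operator on $\mathcal F_{>k}$ commuting with $C$ is unchanged by the identification, so it lies in $\mathcal M$. Conjugating by permutations, we find that $\mathcal M$ contains every $C$-invariant operator supported on finitely many sites. Any operator commuting with $C$ is a weak limit of these: compress it to $L^2(W^n)\otimes\Omega\otimes\Omega\cdots$ and tensor with the identity. Conversely, $C$ commutes with each $\omega(g)$ up to a scalar, and that scalar is $1$ by Lemma 3(3). This proves part 1.

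For part 2, $\varphi$ determines the law of $\beta(x)$ when $x_1,\dots,x_m$ are independent with density $|\Omega|^2$. So it determines $k$. For $m=k$ it also determines the joint law of $\beta$ and the $\gamma_v$, with $v$ in a countable dense set. Indeed, the integral of a character of $\beta$ times a monomial in the $\gamma_v,\overline{\gamma_v}$ is an iterated limit of values of $\varphi$.

Hence, if $(W',\Omega',\omega')$ has the same $\varphi$, there are bases $x$ of $W$ and $x'$ of $W'$ with the same $\beta$ and the same $\gamma_v$. The isometry $x_i\mapsto x_i'$ carries $\Omega$ to $\Omega'$. After this identification $\omega(g)$ and $\omega'(g)$ differ by a scalar, which is $1$ because $\varphi(g)\neq0$. $\square$

Thus $\mathcal F=\bigoplus_\sigma\sigma\otimes\Theta(\omega,\sigma)$, where the $\Theta(\omega,\sigma)$ are nonzero, irreducible and pairwise inequivalent. They are admissible because $K_{>n}$ fixes $L^2(W^n)\otimes\Omega\otimes\Omega\cdots$.

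## 3. Two invariants

In §§3–4, $(\pi,H)$ is an admissible factor representation.

Let $g\in G$, and let $s$ be a permutation moving the support of $g$ beyond $n$. For $\xi,\eta\in H_n$, the number $\langle\pi(sgs^{-1})\xi,\eta\rangle$ does not depend on $s$. Hence $\pi(sgs^{-1})$ has a weak limit as the support moves to infinity.

The limit is central, so it is a scalar $\varphi(g)$. The function $\varphi$ is the *asymptotic spherical function* of $\pi$. It satisfies
$$\langle\pi(g)\xi,\eta\rangle=\varphi(g)\langle\xi,\eta\rangle\qquad(g\in G_{>n},\ \xi,\eta\in H_n).\tag{3}$$
It is invariant under permutations of sites, continuous on each $G_m$, and equal to $1$ on $K$. For $\Theta(\omega,\sigma)$ it is the function in Proposition 4(2). Therefore Proposition 4 proves the criterion for equivalence within the oscillator series.

Next consider the spectral measure $\mathsf P_m$ of $\pi|_{Z_m}$ on $\mathcal H_m$. Call $r\geq 0$ *allowed* if $\mathcal H_r$ contains an invertible matrix. Every $r$ is allowed, except that $r$ must be even when $\mathcal H_r$ consists of alternating matrices. In the split case, the rank of $\beta$ means the common rank of its two components. The rank of any $\beta\in\mathcal H_m$ is allowed.

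For allowed $r$, put $\Pi_r=\mathsf P_r\{\beta\text{ invertible}\}$, with $\Pi_0=1$.

**Lemma 5.** For $m\ge r$ we have $\Pi_r=\mathsf P_m\{\operatorname{rank}\beta\ge r\}$. Moreover $\Pi_r$ is $0$ or $1$.

*Proof.* Restricting a character from $Z_m$ to $Z_r$ takes the upper left $r\times r$ corner of $\beta$. Let $\mathcal S$ be the set of $\beta$ of rank at least $r$ whose corner is singular.

A form of rank at least $r$ has a nondegenerate subspace of dimension $r$. So for each $\beta$, the set of $a\in GL_m(D)$ with $a^*\beta a\in\mathcal S$ lies in a proper algebraic subset, and is Haar null. By Fubini's theorem, some translate of $\mathcal S$ has zero spectral projection. Conjugating by the corresponding $\pi(\ell(a))$ gives $\mathsf P_m(\mathcal S)=0$. This proves the first assertion.

It follows that $\Pi_r$ commutes with all permutations. Since $\Pi_r\in\pi(G_r)''$, it then lies in $\pi(G_{>n})''$ for every $n$. Hence it is central. $\square$

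The *rank* of $\pi$ is the supremum of the allowed $r$ with $\Pi_r=1$. If it equals $k<\infty$, every $\mathsf P_m$ is carried by matrices of rank at most $k$.

## 4. Extracting the vacuum

### 4.1 Restriction to $J_r$

Fix an allowed $r$ with $\Pi_r=1$, and take the central decomposition of $\pi|_{J_r}$. The group $J_r$ is an increasing union of second countable locally compact groups, so the usual disintegration theory applies [D, §§8, 18.7]. Almost every component $(\pi',H')$ has the following properties.

- It is a factor representation of $J_r$.
- There are increasing subspaces $H'_n$ $(n\ge r)$ with dense union, fixed by $K_{>n}$, on which (3) holds with the same $\varphi$.
- $Z_r$ acts by an invertible $\beta\in\mathcal H_r$.
- If $r$ is the rank of $\pi$, the spectral measure of each $Z_m$ is carried by matrices of rank at most $r$.

For the second property, disintegrate the projections onto $H_n$, which belong to $\pi(J_r)''$. Then use (3) on a countable dense set of $g$.

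Fix such a component. Let $W$ have a basis $x=(x_1,\dots,x_r)$ with Gram matrix $\beta$. By (1),
$$\rho(v\otimes x):=\pi'(u(v))$$
is a Weyl system on $X_{>r}\otimes W$. It satisfies $\pi'(g)\rho(w)\pi'(g)^{-1}=\rho(gw)$ for $g\in G_{>r}$.

For a finite set $I$ of sites beyond $r$, Stone–von Neumann identifies $\mathcal B_I=\rho(X_I\otimes W)''$ with $B(L^2(W^I))$. Put $\mathcal B=\bigcup_I\mathcal B_I$. For $a\in B(L^2(W))$, let $a^{(j)}$ be its copy at site $j$.

**Lemma 6.** There is a density operator $\Delta$ on $L^2(W)$ such that
$$\langle a\xi,\eta\rangle=\operatorname{tr}(\Delta^{\otimes I}a)\,\langle\xi,\eta\rangle\tag{4}$$
whenever $\xi,\eta\in H'_n$, $a\in\mathcal B_I$, and $I$ lies beyond $n$.

*Proof.* For $a\in B(L^2(W))$, the number $\langle a^{(j)}\xi,\eta\rangle$ is independent of $j>n$. So $a^{(j)}$ has a weak limit as $j\to\infty$. The limit lies in the centre of $\pi'(J_r)''$ and is therefore a scalar.

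This scalar equals $\langle a^{(n+1)}\xi,\xi\rangle$ for any unit vector $\xi\in H_n'$. It is thus a normal state of $a$, say $\operatorname{tr}(\Delta a)$.

For distinct $j_1,\dots,j_m>n$, the number $\langle a_1^{(j_1)}\cdots a_m^{(j_m)}\xi,\eta\rangle$ is independent of the sites. Sending them to infinity one at a time gives (4) for product operators. Normality gives the general case. $\square$

### 4.2 Finite rank

**Proposition 7.** If $\pi$ has finite rank, it is a multiple of some $\Theta(\omega,\sigma)$.

*Proof.* Take $r$ equal to the rank, and consider a component $\pi'$ as above.

*Step 1: even permutations act by elements of $\mathcal B$.* The set $G^\flat=\{g\in G_{>r}:\pi'(g)\in\mathcal B\}$ is a normal subgroup of $G_{>r}$.

The spectral measure of $\pi'|_{Z_m}$ is carried by matrices of rank $r$ with corner $\beta$. These have the form
$$\begin{pmatrix}\beta&\alpha\\-\varepsilon\alpha^*&-\varepsilon\alpha^*\beta^{-1}\alpha\end{pmatrix}.$$
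The block $\alpha$ is the spectral variable of the operators $\pi'(u(v))$ with all $v_i$ in the span of $e_{r+1},\dots,e_m$. The lower right block is a function of $\alpha$. Hence $z(b)\in G^\flat$ whenever $b$ is supported in the lower right block.

Let $E_{ij}$ be a matrix unit with $i,j>r$ and $i\ne j$. The map $e_j\mapsto\varepsilon f_j$, $f_j\mapsto e_j$ conjugates $z(E_{ij})$ to $\ell(1+E_{ij})$. Even permutation matrices are products of such elementary matrices and their inverses. So $G^\flat$ contains the even permutations of the sites beyond $r$.

*Step 2: the key identity.* Let $g\in G_I$, with $I$ finite and beyond $r$. Choose a Weil operator $\omega(g)\in\mathcal B_I$. Then
$$\pi'(g)=\omega(g)\lambda,$$
where $\lambda$ is a unitary commuting with $\mathcal B$.

By Step 1, $\lambda$ commutes with every even permutation $s$ of the sites beyond $r$. So $\pi'(sgs^{-1})$ is $\lambda$ times the copy of $\omega(g)$ at the sites $sI$. Let $sI$ go to infinity. Equations (3) and (4) give
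$$\varphi(g)\cdot1=\operatorname{tr}\big(\Delta^{\otimes I}\omega(g)\big)\,\lambda.\tag{5}$$

*Step 3: the state is a vacuum.* For $g\in K_I$, equation (5) gives $|\operatorname{tr}(\Delta^{\otimes I}\omega(g))|=1$. For a transposition, $\omega(g)$ is the flip of two tensor factors, so $\operatorname{tr}\Delta^2=1$.

Thus $\Delta$ is the projection onto a unit vector $\Omega$. The same equality for all $g\in K_I$ says that $\Omega$ is a vacuum. By Lemma 3(3), the trace in (5) never vanishes. Hence $\lambda$ is always a scalar, and
$$\pi'(g)=\frac{\varphi(g)}{\langle\omega(g)\Omega^{\otimes I},\Omega^{\otimes I}\rangle}\,\omega(g)\in\mathcal B_I.\tag{6}$$

*Step 4: the component is a multiple of the Fock space.* By (4), the projections $\Delta^{(j)}$ with $j>n$ fix $H_n'$. Write $H'=L^2(W^{n-r})\otimes H''$, using the sites $r+1,\dots,n$. Expand $\xi\in H_n'$ as $\sum\Phi_i\otimes\eta_i$ with orthonormal $\Phi_i$.

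Each vector $\Omega^{\otimes(n-r)}\otimes\eta_i$ is fixed by all the $\Delta^{(j)}$, $j>r$. So vectors fixed by all the $\Delta^{(j)}$ generate $H'$ under $\mathcal B$. Each such unit vector defines the product state of $\Omega^{\otimes\infty}$. Hence the $\mathcal B$-module $H'$ is a multiple of $\mathcal F_{>r}$.

Let $S:G\to G_{>r}$ be the shift of sites by $r$. By (6), $\pi'\circ S$ is a multiple of an oscillator representation whose vacuum coefficient is $\varphi$.

*Step 5: return to $\pi$.* By Proposition 4(2), almost all components give the same oscillator representation $\omega$, up to equivalence. A direct integral of copies of one representation is a multiple of it [D, 8.1.7]. Applying this after tensoring with $\ell^2$, we find that $\pi\circ S$ embeds in a multiple of $\omega$.

Take $0\ne\xi\in H_n$, and a permutation $s$ with $s(j)=j+r$ for $j\le n$. The vector $\xi'=\pi(s)\xi$ does not depend on the choice of $s$. For any given $g$ we may choose $s$ with $sgs^{-1}=S(g)$. Hence
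$$\langle\pi(g)\xi,\xi\rangle=\langle\pi(S(g))\xi',\xi'\rangle\qquad(g\in G).$$

So the cyclic subrepresentation of $\pi$ generated by $\xi$ embeds in a multiple of $\omega$. It therefore contains some $\Theta(\omega,\sigma)$. A factor representation containing an irreducible representation is a multiple of it. $\square$

### 4.3 Infinite rank

**Proposition 8.** If $\pi$ has infinite rank, then $F$ is non-archimedean and
$$\varphi(d_1(a))=0\qquad\text{for all }a\in(R\cap D^\times)\setminus R^\times.\tag{7}$$

*Proof.* Apply §4.1 with an arbitrarily large allowed $r$. Take a unit vector $\xi\in H_n'$ and a site $j>n$. Let $\mu$ be the spectral measure of $\xi$ for the commuting operators $\rho(e_j\otimes y)$, $y\in W$.

By (4), $\mu$ is the position distribution of $\Delta$, so it is absolutely continuous on $W$. The distribution at two sites is $\mu\otimes\mu$. Since $\xi$ is $K_{>n}$-fixed, Lemma 3(1) applies.

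The spectral measure of $\pi'(d_j(a))\xi$ is the image $\mu_a$ of $\mu$ under $x\mapsto\bar a^{-1}x$. Cauchy–Schwarz in the spectral decomposition gives
$$|\varphi(d_1(a))|=|\langle\pi'(d_j(a))\xi,\xi\rangle|\le\int_W\sqrt{d\mu\,d\mu_a}.$$

If $F$ is archimedean and $a>0$, the right side is
$$\Big(\frac{2a}{1+a^2}\Big)^{\frac12\dim_{\mathbb R}W}.$$
Letting $r\to\infty$ gives $\varphi(d_1(a))=0$ for $a\ne1$. This contradicts continuity at $a=1$.

If $F$ is non-archimedean, $\mu$ is the Haar measure of a free $R$-module of rank $r$. For $a$ as in (7), the right side is $|R/\bar aR|^{-r/2}$, which tends to $0$. $\square$

Theorem 1 is now proved for archimedean $F$.

## 5. The lattice series

Let $F$ be non-archimedean. For $v\in X_n$ and $j>n$, define the Eichler transformation
$$T_j(v)x=x+v[e_j,x]-\varepsilon e_j[v,x]-\varepsilon\kappa\,e_j[v,v][e_j,x].$$
This is $u(v)$ with the tuple $e$ replaced by $e_j$.

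Let $A=A_n\oplus\Lambda_{>n}$ be integral. Then $U_A$ contains $K_{>n}$ and all $T_j(v)$ with $v\in A_n$. We will use the following observation.

$(*)$ Two elements of $G_A$ that agree on $X_n$ differ on the right by an element of $K_{>n}$.

The next lemma is a version of Eichler's classical generation argument.

**Lemma 9.** The group $\Gamma$ generated by $K_{>n}$ and the $T_j(v)$, for $v\in A_n$ and $j>n$, contains $U_A\cap G_n$.

*Proof.* Let $g\in U_A\cap G_n$. Choose an $R$-basis $x_1,\dots,x_{2n}$ of $A_n^\#$, and define a linear map $\iota$ on $X_n$ by $\iota x_i=e_{n+i}$.

The coordinates of $\iota$ and of $\iota g^{-1}$ have the form $[v,\cdot]$ with $v\in A_n$. So suitable products $\gamma_1,\gamma_2\in\Gamma$ of Eichler transformations satisfy
$$\gamma_1x=x+\iota x,\qquad\gamma_2\,gx=gx+\iota x\qquad(x\in X_n).$$

Conjugating by $K_{>n}$, we see that $\Gamma$ also contains the transformations $T_j'(v)$ defined with $f_j$ in place of $e_j$. Since $(g-1)x_i\in A_n$, it contains
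$$\gamma_3=\prod_iT'_{n+i}\big(\varepsilon(g-1)x_i\big).$$
Modulo the span of $f_{n+1},\dots,f_{3n}$, this element fixes $X_n$ and sends $\iota x$ to $\iota x+(g-1)x$. Therefore
$$\gamma_3\gamma_1x=gx+\iota x+\nu x,$$
where $\nu$ maps $X_n$ into that span. We have $\nu(A_n^\#)\subset\Lambda$, because $\gamma_3\gamma_1$ preserves $A^\#$.

Both $g$ and $\gamma_3\gamma_1$ are isometries, so $[\iota x,\nu y]+[\nu x,\iota y]=0$. Hence the map $\iota x\mapsto\iota x-\nu x$, fixing all other basis vectors, is an element $h\in K_{>n}$. Now $h\gamma_3\gamma_1$ and $\gamma_2g$ agree on $X_n$, and $(*)$ finishes the proof. $\square$

Let $\pi$ be any admissible representation. For $v\in X$, the weak limit
$$E(v)=\lim_{j\to\infty}\pi(T_j(v))$$
exists, because its matrix coefficients on each $H_n$ stabilize. It is a contraction, and $\pi(g)E(v)\pi(g)^{-1}=E(gv)$.

**Lemma 10.** Let $A$ and $B$ be integral lattices.

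1. The $E(v)$, $v\in A$, are commuting orthogonal projections. For each $\xi$, the set $\{v\in A:E(v)\xi=\xi\}$ is an $R$-submodule.
2. Their infimum $P_A$ is the projection onto the $U_A$-fixed vectors.
3. If $A+B$ is integral, then $P_AP_B=P_{A+B}$.
4. Some $P_A$ is nonzero.

*Proof.* Let $v,w\in A_n$, $a\in R$ and $\xi,\eta\in H_n$. For distinct $i,j>n$,
$$\langle E(v)E(w)\xi,\eta\rangle=\langle\pi(T_i(v)T_j(w))\xi,\eta\rangle .$$
On $X_n$, the product $T_i(v)T_j(w)$ acts by
$$x\mapsto x-\varepsilon\big(e_i[v,x]+e_j[w,x]\big).$$
Replace $(v,w)$ by $(w,v)$ or by $(v,w+va)$. This amounts to composing the last map with an element of $K_{>n}$: the transposition of $i,j$, or the elementary map $e_i\mapsto e_i+e_j\bar a$. By $(*)$, the double coset modulo $K_{>n}$ is unchanged. Since $n$ may be arbitrarily large,
$$E(v)E(w)=E(w)E(v)=E(v)E(w+va).$$
Taking $w=0$ and $a=1$ shows that the contraction $E(v)$ is idempotent, hence an orthogonal projection. The same identities give the submodule property. This proves part 1, and part 3 follows.

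A $U_A$-fixed vector is clearly fixed by $P_A$. Conversely, let $P_A\xi=\xi$, and let $\xi_n$ be the projection of $\xi$ to $H_n$, with $n$ large. For $v\in A_n$, the operator $E(v)$ commutes with $\pi(K_{>n})$, so it fixes $\xi_n$. Hence
$$\langle\pi(T_j(v))\xi_n,\xi_n\rangle=\|\xi_n\|^2\qquad(j>n),$$
and $T_j(v)$ fixes $\xi_n$. By Lemma 9, $U_A\cap G_n$ fixes $\xi_n$. Letting $n\to\infty$ proves part 2.

Finally, let $0\ne\xi\in H_n$. By continuity on $G_{n+1}$, we have $E(v)\xi\to\xi$ as $v\to0$ in $X_n$. For $A=\varpi^l\Lambda_n\oplus\Lambda_{>n}$, with $\varpi$ a uniformizer of $F$, part 1 gives
$$P_A\xi=\prod_{i\le n}E(\varpi^le_i)E(\varpi^lf_i)\,\xi .$$
This tends to $\xi$ as $l\to\infty$, which proves part 4. $\square$

**Lemma 11.** Let $\pi$ be an admissible factor representation satisfying (7). If $A$ and $B$ are integral and $A+B$ is not, then $P_AP_B=0$.

*Proof.* Put $Q=E(e_1)E(f_1)$. A vector in $QH_n$ is fixed by $K_{>n}$, and by $E(v)$ for all $v\in\Lambda$ supported on $I=\{1\}\cup\{n+1,n+2,\dots\}$. By Lemma 10(2) for the group $G_I$, it is fixed by $K_I$. In particular it is fixed by the transposition of the sites $1$ and $n+1$. So (3) gives
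$$Q\pi(g)Q=\varphi(g)Q\qquad(g\in G_1).\tag{8}$$

Choose $v\in A$ and $w\in B$ with $[v,w]\notin R$. By adding vectors from $\Lambda_{>n}\subset A\cap B$, with $n$ large, we can change their Gram matrix by any $\varepsilon$-hermitian matrix $(s_{ij})$ over $R$. Indeed, the vectors $e_{n+j}+\sum_if_{n+i}\kappa s_{ij}$ have Gram matrix $(s_{ij})$.

We may therefore assume that $v,w$ are isotropic and $[v,w]=\bar a^{-1}$, with $a$ as in (7). In the split case, this is arranged by replacing an integral component of $[v,w]$, if there is one, by $1$.

Now $va,w$ is a hyperbolic pair. By Witt's theorem we may conjugate so that $v=e_1a^{-1}$ and $w=f_1$. Put $d=d_1(a)$. Any two vectors whose Gram matrix is integral lie in an integral lattice, so Lemma 10(1) gives
$$\begin{aligned}
E(v)E(w)&=E(e_1a^{-1})\,E(e_1)\,E(f_1\bar a)\,E(f_1)\\
&=E(e_1a^{-1})\,E(f_1\bar a)\,Q\\
&=\pi(d)^{-1}Q\,\pi(d)\,Q .
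\end{aligned}$$
This vanishes by (8) and (7). Since $P_A\le E(v)$ and $P_B\le E(w)$, we get $P_AP_B=0$. $\square$

**Proposition 12.** An admissible factor representation of infinite rank contains some $I(A,\tau)$.

*Proof.* Choose an integral lattice $A$ with $P_A\ne0$ and $|A^\#/A|$ minimal. Let $g\notin G_A$. The lattices $A$ and $gA$ have the same index in their duals, so $A+gA$ strictly contains $A$.

If $A+gA$ is integral, then $P_AP_{gA}=P_{A+gA}=0$ by minimality. Otherwise $P_AP_{gA}=0$ by Proposition 8 and Lemma 11.

Thus the spaces $\pi(g)P_AH$, for $g\in G/G_A$, are mutually orthogonal. Their sum is $\operatorname{Ind}_{G_A}^G(P_AH)$. By Lemma 10(2), $P_AH$ is a nonzero representation of the finite group $G_A/U_A$. Take an irreducible summand $\tau$. $\square$

**Proposition 13.** The $I(A,\tau)$ are admissible and irreducible, and their asymptotic spherical function is $1_K$. The equivalence class of $I(A,\tau)$ determines $(A,\tau)$ up to conjugacy.

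*Proof.* Write the induced space as $\bigoplus_{B\in GA}H_B$. The fibre $H_B$ is fixed by $U_B$. This group meets each $G_m$ in an open subgroup and contains some $K_{>n}$. So the representation is continuous and admissible.

If $v\in B$, then $E(v)$ is the identity on $H_B$. Suppose $v\notin B$, and choose $n$ with $v\in X_n$ and $B=B_n\oplus\Lambda_{>n}$. For distinct $i,j>n$, the vector $T_i(v)^{-1}T_j(v)f_j$ has $X_n$-component $v$, so it is not in $B$. Thus the lattices $T_j(v)B$ are pairwise distinct, and $E(v)$ vanishes on $H_B$.

Consequently, for any integral lattice $A'$, the operator $P_{A'}$ projects onto $\bigoplus_{B\supset A'}H_B$. In particular $P_A$ projects onto $H_A$, and it lies in the von Neumann algebra of the representation. A commuting operator therefore preserves $H_A$. It is scalar there by Schur's lemma, and hence scalar everywhere.

The orbit $GA$ is the set of maximal integral lattices $A'$ with $P_{A'}\ne0$. The representation $\tau$ is the action of $G_A$ on the range of $P_A$. So both are determined by the equivalence class.

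Finally, for large $n$ and $g\in G_{>n}\setminus K_{>n}$ we have $gA\ne A$. Applying (3) to a vector of $H_A$ gives $\varphi(g)=0$. $\square$

**Proof of Theorem 1.** Part 1 follows from Propositions 4 and 13. Part 2 follows from Propositions 7, 8 and 12, since a factor representation containing an irreducible one is a multiple of it. The equivalence criteria were proved in §3 and Proposition 13. The two series are disjoint because $\varphi$ vanishes nowhere for the oscillator series and equals $1_K$ for the lattice series. $\square$

## 6. The general linear groups

Let $D=F\times F$. A partial Fourier transform identifies $L^2(W^n)$ with $L^2(\operatorname{Mat}_{2n\times k}(F))$. There $G_n=GL(2n,F)$ and $U(W)=GL(k,F)$ act by normalized left and right multiplication.

*Proof of Corollary 2.* The group $GL(k,F)$ is transitive on the self-dual lattices of $W$. So for each $k$ there is one vacuum up to isometry: the indicator function of the integer matrices. Its stabilizer is $C=GL(k,\mathcal O)$. The oscillator representations are the twists of the natural action by the characters $\chi\circ\det$. This gives the first list, and their vacuum coefficients are the stated functions.

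An integral lattice in $X$ is the same as a pair of lattices $L\subset L'$ in $\bigoplus_{j\geq1}F$, both standard beyond some coordinate. By the elementary divisor theorem, the $G$-orbit of the pair is determined by the module $L'/L\cong\bigoplus_{i\le l}\mathcal O/\varpi^{\lambda_i}$, with all $\lambda_i\geq1$. Every automorphism of this module lifts to $\mathcal O^l$, and the lift is invertible by Nakayama's lemma. Hence $G_A/U_A=\operatorname{Aut}(L'/L)$. This gives the second list.

An irreducible representation with a $K$-fixed vector is admissible, because $\bigcup H_n$ is invariant. By (3) with $n=0$, its spherical function is $\varphi$. All the listed functions occur, in $\Theta(\omega,1)$ and in $I(\Lambda,1)=\ell^2(G/K)$. $\square$

For $F=\mathbb R$, a vacuum is the product over the rows $x\in\mathbb R^k$ of the functions $e^{-Q(x)}$. Up to $GL(k,\mathbb R)$ we have $Q=\sum_j(1+is_j)x_j^2$ with real $s_j$. So the irreducible admissible representations of $(GL(\infty,\mathbb R),O(\infty))$ are parametrized without repetition by:

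- a character $|\det|^{it}$;
- real numbers $s_1<\dots<s_l$ $(l\geq 0)$ with multiplicities $k_1,\dots,k_l\ge1$;
- an irreducible representation of $O(k_1)\times\dots\times O(k_l)$.
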